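\documentclass[12pt,reqno]{article}
\usepackage{a4wide,amsmath,amssymb,hyperref}

\newtheorem{df}{Definition}[section]
\newtheorem{lemma}[df]{Lemma}
\newtheorem{prop}[df]{Proposition}
\newtheorem{thm}[df]{Theorem}
\numberwithin{equation}{section}

\newcommand{\bbB}{\mathbb B}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\fl}{\operatorname{fl}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

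\begin{document}

\title{Failure of Fourier's law for an anharmonic chain\\ with momentum exchange between two thermostats}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an unpinned chain of $N$ anharmonic oscillators, with random exchanges of momenta between neighbours and a Langevin thermostat at each end. Its thermal conductivity $\kappa_N$, defined by the linear response of the stationary current to the temperature difference, is expected to diverge with $N$. We prove that $c\log N\le\kappa_N\le CN^{4/5}$. This holds at every temperature and every positive exchange rate, for a class of interactions that contains all confining Fermi--Pasta--Ulam--Tsingou potentials. The lower bound comes from Thomson's principle, applied to explicit flows that describe long sound waves absorbed by the thermostats.
\end{abstract}

\section{Introduction}

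We study heat conduction in a chain of $N\ge2$ particles of unit mass with free ends. The particles are labelled by $x\in\{1,\dots,N\}$, and the springs by the half-integers $y\in\bbB=\{3/2,\dots,N-1/2\}$. The spring $y$ joins the particles $y^\pm=y\pm1/2$. In terms of the momenta $p_x$ and the stretches $r_y$, the energy is
\[
H=\sum_{x=1}^N\frac{p_x^2}{2}+\sum_{y\in\bbB}V(r_y).
\]
Writing $\partial_x=\partial/\partial p_x$, we have the Liouville operator
\[
\cA=\sum_{y\in\bbB}\Big\{(p_{y^+}-p_{y^-})\partial_{r_y}+V'(r_y)(\partial_{y^-}-\partial_{y^+})\Big\}.
\]
Neighbouring particles exchange their momenta at rate $\ga$, and the end particles are coupled, with strength $\la>0$, to thermostats at temperatures $T_L$ and $T_R$. The resulting Markov process has the generator
\begin{equation}\label{gen}
\cL=\cA+\ga\sum_{y\in\bbB}(\si_y-1)+\la(T_L\partial_1^2-p_1\partial_1)+\la(T_R\partial_N^2-p_N\partial_N),
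\end{equation}
where $\si_y$ interchanges $p_{y^-}$ and $p_{y^+}$. The exchanges conserve the energy, the momentum and the length of the chain.

We assume that $V\in C^\infty(\bbR)$, that each of its derivatives grows at most polynomially, and that
\begin{equation}\label{V}
\inf_{r\in\bbR}V''(r)>-\infty,\qquad \liminf_{|r|\to\infty}V'(r)\,{\rm sign}\,r>0.
\end{equation}
Any non-constant polynomial that is bounded below qualifies. The main example is the Fermi--Pasta--Ulam--Tsingou (FPUT) potential $V(r)=c_2r^2+c_3r^3+c_4r^4$, with $c_4>0$. No symmetry, convexity or smallness is required. Since $\cL H\le\la(T_L+T_R)$, the process does not explode. When $T_L=T_R=T$, the Gibbs measure $\nu_T\propto e^{-H/T}dr\,dp$ is invariant.

The conductivity is defined as in \cite{BLR}, by letting the temperature difference vanish at a fixed length.

\begin{prop}\label{prop-ness}
Suppose that $\ga>0$ and $T_R=T>0$. If $|T_L-T|$ is sufficiently small, depending on $N$, then the process has exactly one invariant probability measure $\mu$ with a density in $L^2(\nu_T)$. Let $J_N=\la\int(T_L-p_1^2)\,d\mu$ be its energy current. Then the following limit exists:
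\begin{equation}\label{kappa}
\kappa_N=\lim_{T_L\to T}\frac{NJ_N}{T_L-T}.
\end{equation}
\end{prop}

Fourier's law asserts that $\kappa_N$ has a finite limit as $N\to+\infty$, while ballistic transport corresponds to $\kappa_N$ of order $N$. We show that neither occurs.

\begin{thm}\label{main}
Under the above assumptions on $V$, for any $T,\ga,\la>0$ there exist $c,C>0$ such that
\begin{equation}\label{main-eq}
c\log N\le\kappa_N\le CN^{4/5},\qquad N\ge2.
\end{equation}
\end{thm}

The simplest case of our argument needs no noise in the bulk. To state it, consider the equilibrium process at temperature $T$ and the regularized Kubo formula for an open system, cf.\ \cite{KDN}:
\[
\kappa_{N,\delta}=N\Big(\la-\frac{\la^2}{T^2}\int_0^{+\infty}e^{-\delta t}\Cov\big(p_1^2(t),p_1^2(0)\big)dt\Big),\qquad\delta>0.
\]

\begin{prop}\label{prop-det}
If $\ga>0$, then $\kappa_{N,\delta}\to\kappa_N$ as $\delta\to0$. For every $\ga\ge0$, and so also for the FPUT chain without exchanges,
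\[
\liminf_{\delta\to0}\kappa_{N,\delta}\ge\frac{\la}{2\big(1+\la^2T^{-1}\Var_{\nu_T}(r_y)\big)},\qquad N\ge2.
\]
\end{prop}

Let us point out what is not proved here. The bounds \eqref{main-eq} are not expected to be sharp: the predicted order is $N^{1/3}$ for a generic potential and $N^{1/2}$ for an even one \cite{NR,Sp}. We do not treat a temperature difference that stays fixed as $N\to+\infty$, and the divergence of the conductivity for $\ga=0$ remains open.

The proof is guided by the work of Komorowski, Olla and Ryzhik \cite{KOR} on a phonon Boltzmann equation with a thermostatted interface. In that model, heat is carried by low frequency phonons that make long flights. The thermostat absorbs them with a probability that stays positive as the frequency vanishes, and the limit is controlled by a Dirichlet form in which absorption is a separate term. No kinetic description is available at a fixed anharmonicity, so we carry out this idea directly on the generator \eqref{gen}.

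We write $\kappa_N/N$ as a Dirichlet form, which gives a Thomson principle. For each integer $s$ we then construct a flow that represents sound waves of length $s$. Its flux into the thermostat is independent of $s$, which is the counterpart of the positive absorption probability. Its energy is $O(Ns)$, by an exact algebraic identity that accounts for the whole nonlinearity. The flows for different $s$ are essentially orthogonal, so they act as resistors in parallel, and their total conductance is of order $\sum_s(Ns)^{-1}\sim N^{-1}\log N$. The upper bound uses the same identities, with the energy of the long waves as a test function.

Divergent conductivity of unpinned chains has been observed numerically since \cite{LLP97}, and in \cite{BDL,ILOS} for anharmonic chains with momentum conserving noise. Finite conductivity has also been reported for asymmetric potentials \cite{ZZWZ}, and we refer to \cite{LLP26} for a recent review. The rigorous results that we know of fall into two groups.

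The first concerns the Green--Kubo integral of an infinite or periodic system. Basile, Bernardin and Olla \cite{BBO} proved its divergence for a harmonic chain with momentum conserving noise, and obtained only upper bounds in the anharmonic case. For a related model with two conserved quantities, anomalous transport was proved for exponential interactions in \cite{BG}, and for a quartic perturbation that vanishes in the scaling limit in \cite{BGJS}. Doyon \cite{Do} derived lower bounds on superdiffusion under clustering assumptions. No general argument is known that transfers such results to \eqref{kappa}.

The second group concerns chains between thermostats. The harmonic chain without noise is ballistic \cite{RLL}. For the harmonic chain with exchanges, a current of order $N^{-1/2}$ was found in \cite{LMP} by a continuum approximation, and Komorowski and Olla \cite{KO} derived the hydrodynamic limit, with an upper bound of this order on the time-averaged current. For a class of pinned anharmonic chains the current is known to be positive \cite{EPR}, with no information on its dependence on $N$. To our knowledge, Theorem \ref{main} is the first proof that the conductivity between two thermostats diverges for a chain with an FPUT interaction.

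Several of our tools have antecedents. Thomson's principle for non-reversible dynamics is developed in \cite{GL,LMS}. Lower bounds from test functions that are quadratic in the conserved fields appear in \cite{LQSY,BG,Pr,Do}. The exchange noise, and its use together with $\cA$ to control functions of the stretches, go back to \cite{FFL}. The construction of the steady state follows the hypocoercive scheme of \cite{DMS}.

\section{Some preliminaries}\label{sec2}

Rescaling $(r,p)$ by $\sqrt T$ and replacing $V$ by $T^{-1}V(\sqrt T\,\cdot)$, we may assume that $T=1$. We denote by $\langle\cdot\rangle$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the mean, the scalar product and the norm in $L^2=L^2(\nu_1)$. A function is centered if its mean vanishes. The constants $c,C$ depend only on $V,\ga,\la$, while $C_N$ may also depend on $N$. Let $\cP\subset L^2$ be the space of smooth functions all of whose derivatives grow at most polynomially.

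Under $\nu_1$ all the variables are independent and $\cA$ is antisymmetric. The adjoint of $\partial_x$ is $\partial_x^*=p_x-\partial_x$, and $\|\partial_x^*f\|^2=\|\partial_xf\|^2+\|f\|^2$. For $T_L=1+\eps$ and $T_R=1$ the generator is
\[
\cL_\eps=\cA+\ga\sum_{z\in\bbB}(\si_z-1)-\la\partial_1^*\partial_1-\la\partial_N^*\partial_N+\eps\la\partial_1^2 .
\]
For $f,u\in L^2$ we write $\cL_\eps^*f=u$ if $\langle f,\cL_\eps F\rangle=\langle u,F\rangle$ for all $F\in C_c^\infty$. Cutting off with a function of $H$ extends this to all $F\in\cP$. We set
\[
\cD(f)=\frac\ga2\sum_{z\in\bbB}\|\si_zf-f\|^2+\la\|\partial_1f\|^2+\la\|\partial_Nf\|^2 .
\]

\subsection{The conductance as a Dirichlet form}

The next two lemmas are proved in Appendix \ref{app}, together with Proposition \ref{prop-ness}.

\begin{lemma}\label{lm-energy}
Suppose that $\ga\ge0$, $|\eps|\le1/4$, and $f,\cL_\eps^*f\in L^2$. Then $\cD(f)<+\infty$ and
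\begin{equation}\label{energy}
\cD(f)=-\langle f,\cL_\eps^*f\rangle+\eps\la\langle\partial_1f,\partial_1^*f\rangle .
\end{equation}
\end{lemma}

\begin{lemma}\label{lm-h}
If $\ga>0$, there is a unique centered $h\in L^2$ with $\cL_0^*h=-\la(p_1^2-1)$. The conductance $G_N:=\kappa_N/N$ equals $\la-\la\langle h,p_1^2-1\rangle$.
\end{lemma}

Since $p_1^2-1=\partial_1^*p_1$, identity \eqref{energy} gives $\cD(h)=\la\langle\partial_1h,p_1\rangle=\la-G_N$. Expanding the square, we obtain
\begin{equation}\label{G}
G_N=\frac\ga2\sum_{z\in\bbB}\|\si_zh-h\|^2+\la\|\partial_1h-p_1\|^2+\la\|\partial_Nh\|^2 .
\end{equation}
The equation for $h$ says that, for $F\in\cP$,
\begin{equation}\label{weak}
\langle h,\cA F\rangle=\frac\ga2\sum_{z\in\bbB}\langle\si_zh-h,\si_zF-F\rangle+\la\langle\partial_1h-p_1,\partial_1F\rangle+\la\langle\partial_Nh,\partial_NF\rangle .
\end{equation}

\begin{df}
A flow is a family $g=((g_z)_{z\in\bbB},g_L,g_R)$ of functions in $\cP$ such that $\si_zg_z=-g_z$. Its divergence, energy and flux are
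\begin{gather*}
\dv g=\sum_{z\in\bbB}g_z+\partial_1^*g_L+\partial_N^*g_R,\\
\cE(g)=\sum_{z\in\bbB}\|g_z\|^2+\|g_L\|^2+\|g_R\|^2,\qquad \fl(g)=\langle p_1,g_L\rangle .
\end{gather*}
\end{df}

\begin{lemma}\label{lm-three}
Suppose that $\ga>0$, $F\in\cP$, $g$ is a flow, and $u\in L^2$ satisfies $\bbE[u|r]=0$. Then
\begin{align}
|\langle h,\cA F\rangle|^2&\le G_N\cD(F),\label{b1}\\
|\langle h,\dv g\rangle-\fl(g)|^2&\le CG_N\cE(g),\label{b2}\\
|\langle h,u\rangle|^2&\le CG_NN^2\|u\|^2.\label{b3}
\end{align}
In particular, we have Thomson's principle:
\begin{equation}\label{thomson}
\mbox{if }\ \cA F=\dv g,\ \mbox{ then }\ \fl(g)^2\le CG_N\big(\cD(F)+\cE(g)\big).
\end{equation}
\end{lemma}
\proof
The first two bounds follow from the Cauchy--Schwarz inequality, \eqref{G}, \eqref{weak} and
\[
\langle h,\dv g\rangle-\fl(g)=-\frac12\sum_z\langle\si_zh-h,g_z\rangle+\langle\partial_1h-p_1,g_L\rangle+\langle\partial_Nh,g_R\rangle .
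\]
Let $E_x$ denote the average over $p_x$, and let $z=x+1/2$. As $E_x=\si_zE_{x+1}\si_z$, we have $\|f-E_xf\|\le\|f-E_{x+1}f\|+\|\si_zf-f\|$. The Gaussian Poincar\'e inequality gives $\|f-E_Nf\|\le\|\partial_Nf\|$. Hence, by the Efron--Stein inequality,
\begin{equation}\label{poinc-p}
\|f-\bbE[f|r]\|^2\le\sum_x\|f-E_xf\|^2\le N^2\Big(\sum_z\|\si_zf-f\|^2+\|\partial_Nf\|^2\Big).
\end{equation}
Taking $f=h$, we get \eqref{b3}.
\qed

\subsection{The longest wave: proof of Proposition \ref{prop-det}}

Let $(Q_t)$ be the equilibrium semigroup on $L^2$, and $h_\delta=\la\int_0^{+\infty}e^{-\delta t}Q_t^*(p_1^2-1)dt$. Then
\[
\cL_0^*h_\delta=\delta h_\delta-\la(p_1^2-1),\qquad G:=\kappa_{N,\delta}/N=\la-\la\langle h_\delta,p_1^2-1\rangle .
\]
We have $\|\delta h_\delta\|\le\sqrt2\la$. If $\ga>0$, estimate \eqref{apriori} below shows that $h_\delta$ is bounded in $L^2$. It therefore converges weakly to $h$, and $\kappa_{N,\delta}\to\kappa_N$.

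Now let $\ga\ge0$. By \eqref{energy}, $G\le\la$, and $G$ equals $\delta\|h_\delta\|^2$ plus the right side of \eqref{G} evaluated at $h_\delta$. Identity \eqref{weak} holds for $h_\delta$ with the additional term $\delta\langle h_\delta,F\rangle=O(\sqrt\delta)$. Take $F=PR$, where $P=\sum_xp_x$ and $R=\sum_y(r_y-\langle r_y\rangle)$. It is invariant under the exchanges, and $\cA F=P(p_N-p_1)=\partial_N^*P-\partial_1^*P$. Thus
\[
1=\langle\partial_Nh_\delta,P-\la R\rangle-\langle\partial_1h_\delta-p_1,P+\la R\rangle+O(\sqrt\delta).
\]
Since $\|P\pm\la R\|^2\le N(1+\la^2\Var r_y)$, the Cauchy--Schwarz inequality ends the proof.
\qed

\section{The flow carried by a sound wave}\label{sec3}

From now on $\ga>0$ and $N$ is large. By \eqref{G} and Proposition \ref{prop-det} we have $0<G_N\le\la$, so finitely many values of $N$ affect only the constants in \eqref{main-eq}.

\subsection{Elementary flows}

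We set $p_x=0$ for $x\notin\{1,\dots,N\}$. For a function $f$ on $\bbR$ we write $f_y=f(r_y)$ if $y\in\bbB$, and $f_y=0$ for the other half-integers. The tension is $v_y=V'_y$. For every half-integer $z$ we let
\[
\nabla p_z=p_{z^+}-p_{z^-},\qquad \theta_z=\tfrac12(\nabla p_z)^2,\qquad m_z=p_{z^-}p_{z^+}.
\]
With these conventions, $\cA p_x=v_{x+1/2}-v_{x-1/2}$ for every integer $x$. We shall use two kinds of flows repeatedly.

\medskip
\noindent(F1) If $Y\in\cP$ does not depend on $p_{z^-}$ and $p_{z^+}$, then $Y\nabla p_z$ is the divergence of a flow with a single component, zero flux, and energy at most $2\|Y\|^2$. Indeed, it is odd under $\si_z$ if $z\in\bbB$. It equals $\partial_1^*Y$ if $z=1/2$, and $-\partial_N^*Y$ if $z=N+1/2$. For other $z$ it vanishes.

\medskip
\noindent(F2) If $y,y'\in\bbB$, then $\theta_{y'}-\theta_y=\sum_zd_z$, where $z$ runs from $y$ to $y'$, and $d_z$ is a quadratic polynomial in $p_{z^\pm},p_{z^\pm\pm1}$ with bounded coefficients that is odd under $\si_z$. This follows by summing the identities
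\[
\theta_{z+1}-\theta_z=(1-\si_z)\theta_{z+1}+(\si_{z+1}-1)\theta_z .
\]

All norms below are estimated by one rule. Call a product of a bounded number of centered functions of distinct variables a \emph{monomial}. Two monomials are orthogonal unless they involve the same variables. Hence $\|\sum_ic_iX_i\|^2\le C\sum_ic_i^2$, provided that the monomials $X_i$ have bounded norms and each set of variables occurs a bounded number of times. We often apply this conditionally on $p$.

\subsection{A decomposition of the tension}

In this subsection means and covariances refer to one stretch $r$. Define $a,b$ by
\[
a\Var r+b\Cov(r,V)=1,\qquad a\Cov(r,V)+b\big(\Var V+\tfrac12\big)=0 .
\]
The matrix of this system is positive definite, so $a>0$. In fact $\sqrt a$ is the speed of sound. The projection of $v_y$ on the conserved quantities is
\[
\pi_y=a(r_y-\langle r\rangle)+b(V_y-\langle V\rangle)+\frac b4\big(p_{y^-}^2+p_{y^+}^2-2\big),\qquad y\in\bbB,
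\]
and we set $\pi_y=0$ for $y\notin\bbB$. With $\alpha_x=a+\frac b2(v_{x-1/2}+v_{x+1/2})$, we have $\cA\pi_y=\alpha_{y^+}p_{y^+}-\alpha_{y^-}p_{y^-}$ for $y\in\bbB$. Thus, for any family $(Y_t)$ indexed by the half-integers,
\begin{equation}\label{parts}
\sum_{y\in\bbB}Y_y\,\cA\pi_y=\alpha_Np_NY_{N+1/2}-\alpha_1p_1Y_{1/2}-\sum_{x=1}^N\alpha_xp_x\big(Y_{x+1/2}-Y_{x-1/2}\big).
\end{equation}

\begin{lemma}\label{lm-tension}
There exist smooth centered functions $\phi,\chi$ on $\bbR$, whose derivatives of all orders grow at most polynomially, such that
\begin{equation}\label{tension}
v_y=\pi_y+(\phi_yv_y-\phi'_y\theta_y)+\chi_y(\theta_y-1)-\frac b2m_y,\qquad y\in\bbB .
\end{equation}
\end{lemma}
\proof
Let $w=V'-a(r-\langle r\rangle)-b(V-\langle V\rangle)$. Since $\langle V'f\rangle=\langle f'\rangle$, the choice of $a,b$ gives $\langle w\rangle=\langle wr\rangle=0$ and $\langle wV\rangle=b/2$. The function
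\[
\phi(r)=e^{V(r)}\int_r^{+\infty}we^{-V}=-e^{V(r)}\int_{-\infty}^rwe^{-V}
\]
solves Stein's equation $V'\phi-\phi'=w$. It grows at most polynomially by \eqref{V}, and so do its derivatives by the equation. Integration by parts gives $\langle wf\rangle=\langle\phi f'\rangle$. Therefore $\langle\phi\rangle=\langle wr\rangle=0$ and $\langle\phi'\rangle=\langle\phi V'\rangle=\langle wV\rangle=b/2$. Set $\chi=\phi'-b/2$. Then
\[
\phi_yv_y-\phi_y'\theta_y+\chi_y(\theta_y-1)=w_y-\frac b2(\theta_y-1)=w_y-\frac b4\big(p_{y^-}^2+p_{y^+}^2-2\big)+\frac b2m_y,
\]
which is \eqref{tension}.
\qed

\subsection{The test function of length $s$}

Fix an integer $s$ with $4\le s\le\sqrt N$. For a half-integer $y$, define
\[
P_y^-=\sum_{y-s<x<y}p_x,\qquad P_y^+=\sum_{y<x<y+s}p_x,\qquad P_y=P_y^-+P_y^+,\qquad\Phi_y=v_{y+s}-v_{y-s}.
\]
We do not display the dependence of these quantities on $s$. They satisfy
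\begin{equation}\label{AP}
\cA P_y^-=v_y-v_{y-s},\qquad\cA P_y^+=v_{y+s}-v_y,\qquad\cA P_y=\Phi_y,\qquad\sum_{y\in\bbB}v_y\Phi_y=0 .
\end{equation}
Let $y^*=y+2s$ if $y\le N/2$, and $y^*=y-2s$ otherwise, so that $y^*\in\bbB$ whenever $y\in\bbB$. With all sums over $y\in\bbB$, we set
\[
F^1_s=\sum_y\pi_yP_y,\qquad F^2_s=\sum_y\phi_y\big(P_y^-v_{y+s}+P_y^+v_{y-s}\big),\qquad F^3_s=\sum_y\chi_y(\theta_{y^*}-1)P_y,
\]
and
\[
F_s=F_s^1+F_s^2+F_s^3-\frac b2(p_2+\dots+p_{N-1}).
\]
The function $F^1_s$ is, up to a factor, the difference between the energies of the right- and left-moving waves of length at least $s$. The other two correct for the nonlinearity.

\begin{prop}\label{prop-flow}
There is a flow $g^s$ such that $\cA F_s=\dv g^s$ and $\fl(g^s)=-a$.
\end{prop}
\proof
We claim that $\cA F_s=D_0+\dots+D_7$, where
\begin{align*}
D_0&=\partial_N^*\big(\alpha_NP_{N+1/2}\big)-\partial_1^*\big(\alpha_1P_{1/2}\big),\\
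D_1&=\sum_y\phi_y'\nabla p_y\Big\{\big(P_y^-+\tfrac12\nabla p_y\big)v_{y+s}+\big(P_y^+-\tfrac12\nabla p_y\big)v_{y-s}\Big\},\\
D_2&=\sum_y\phi_y\big(P_y^-V''_{y+s}\nabla p_{y+s}+P_y^+V''_{y-s}\nabla p_{y-s}\big),\\
D_3&=\sum_y\chi_y'\nabla p_y\,(\theta_{y^*}-1)P_y,\\
D_4&=\sum_y\chi_yP_y\big(v_{y^*+1}-2v_{y^*}+v_{y^*-1}\big)\nabla p_{y^*},\\
D_5&=\sum_y\chi_y\Phi_y(\theta_{y^*}-\theta_y),\\
D_6&=-\frac b2\sum_yv_y\sum_{x=y^\pm}p_x(p_{x+s}-p_{x-s}),\\
D_7&=\frac b2\sum_ym_y\Phi_y=\frac b2\sum_yv_y(m_{y-s}-m_{y+s}).
\end{align*}
Apply \eqref{parts} with $Y=P$. Since $P_{x+1/2}-P_{x-1/2}=p_{x+s}-p_{x-s}$ and $\sum_xp_x(p_{x+s}-p_{x-s})=0$, we get
\[
\cA F^1_s=\sum_y\pi_y\Phi_y+D_0+D_6+\alpha_N-\alpha_1 .
\]
Here $\alpha_N-\alpha_1=\frac b2\cA(p_2+\dots+p_{N-1})$, which is cancelled by the last term of $F_s$. Next, \eqref{AP} gives
\[
v_{y+s}\,\cA P_y^-+v_{y-s}\,\cA P_y^+=v_y\Phi_y,
\]
because the two products $v_{y-s}v_{y+s}$ cancel. Using also $\cA f_y=f'_y\nabla p_y$, we obtain
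\begin{align*}
\cA F_s^2&=\sum_y(\phi_yv_y-\phi_y'\theta_y)\Phi_y+D_1+D_2,\\
\cA F_s^3&=\sum_y\chi_y(\theta_y-1)\Phi_y+D_3+D_4+D_5 .
\end{align*}
By \eqref{tension}, the three displayed sums containing $\Phi_y$ add up to $\sum_y(v_y+\frac b2m_y)\Phi_y$. This equals $D_7$ by \eqref{AP}, and the claim follows.

It remains to recognize each $D_i$ as a divergence. The term $D_0$ corresponds to $g_L=-\alpha_1P_{1/2}$ and $g_R=\alpha_NP_{N+1/2}$, with flux $-\langle\alpha_1\rangle=-a$. All the other terms have zero flux. Each summand of $D_1,\dots,D_4$ is $\nabla p_z$ times a function invariant under $\si_z$, where $z$ is $y$, $y\pm s$, $y$ and $y^*$, respectively. For $D_5$ we use (F2). For $D_6$ we write
\begin{equation}\label{path1}
p_x(p_{x+s}-p_{x-s})=\sum_{x-s<z<x}p_{x+s}\nabla p_z+\sum_{x<z<x+s}p_{x-s}\nabla p_z .
\end{equation}
For $D_7$, with $x=y^--s$ and $x'=y^++s$, we write
\begin{equation}\label{path2}
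m_{y+s}-m_{y-s}=\sum_{x+1<z<x'}p_x\nabla p_z+\sum_{x<z<x'-1}p_{x'}\nabla p_z .
\end{equation}
In \eqref{path1} and \eqref{path2} the momentum that multiplies $\nabla p_z$ is never $p_{z^-}$ or $p_{z^+}$, so (F1) applies. We let $g^s$ be the sum of all these flows.
\qed

\section{Proof of Theorem \ref{main}: the lower bound}\label{sec4}

Let $n=\lfloor\sqrt N\rfloor$. We superpose the waves with the weights $\rho_s=1/(s\Lambda)$, $4\le s\le n$, where $\Lambda=\sum_{s=4}^n1/s$. Then
\[
\sum_s\rho_s=1,\qquad\Sigma:=\sum_ss\rho_s^2=\frac1\Lambda\le\frac C{\log N}.
\]
Set $F=\sum_s\rho_sF_s$ and $g=\sum_s\rho_sg^s$, so that $\cA F=\dv g$ and $\fl(g)=-a$. By \eqref{thomson}, the bound $G_N\ge cN^{-1}\log N$ follows from the next two lemmas.

\begin{lemma}
We have $\cE(g)\le C(N\Sigma+n)$.
\end{lemma}
\proof
The flow of $D_0$ has energy at most $Cs\le Cn$ for each $s$, and so does its average. We fix a spring $z$, or one of the two ends, and show that the corresponding component of the averaged flow of each $D_i$, $i\ge1$, has squared norm at most $C\Sigma$.

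For $D_1,\dots,D_4$ the component is a sum, with the weights $\rho_s$, of at most two terms for each $s$. Each of them has squared norm at most $Cs$. They are mutually orthogonal, for the following reasons.
\begin{itemize}
\item In $D_1$ the terms carry distinct centered factors $v_{z\pm s}$, independent of $p$ and $r_z$.
\item In $D_2$ the same is true of the factors $\phi_{z\pm s}$.
\item In $D_3$, if $s<s'$, the centered factor $\theta_{z\pm2s'}-1$ is independent of all the other factors of the terms $s$ and $s'$.
\item In $D_4$ the terms carry distinct centered factors $\chi_{z\pm2s}$, independent of $p$ and of $r_{z-1},r_z,r_{z+1}$.
\end{itemize}

For $D_5$ the component is $\sum\rho_s\chi_y(v_{y+s}-v_{y-s})d_z^{y,s}$. The sum is over pairs $(y,s)$ with $|y-z|\le2s$, and the $d_z^{y,s}$ are functions of $p$ with bounded norms. Given $p$, this is a combination of the monomials $\chi_yv_{y'}$, in which each set $\{y,y'\}$ occurs at most twice. There are at most $Cs$ terms for each $s$, so the squared norm is at most $C\Sigma$.

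For $D_6$ and $D_7$, by \eqref{path1} and \eqref{path2}, the coefficient of $\nabla p_z$ is a combination of monomials $v_yp_x$. For each $s$ there are at most $Cs$ of them, with coefficients $O(\rho_s)$. As $|x-y|=s\pm1/2$, each monomial occurs a bounded number of times. We conclude by (F1).
\qed

\begin{lemma}
We have $\cD(F)\le C(N\Sigma+n)$.
\end{lemma}
\proof
The last term of $F_s$ contributes a constant. For the thermostat at $x=1$ we have
\begin{gather*}
\partial_1F_s^1=\sum_{y<s+1}\pi_y+\frac b2p_1P_{3/2},\qquad\partial_1F_s^2=\sum_{y<s+1}\phi_yv_{y+s},\\
\partial_1F_s^3=\sum_{y<s+1}\chi_y(\theta_{y^*}-1).
\end{gather*}
Each has squared norm at most $Cs$, hence $\|\partial_1F\|^2\le Cn$. The other end is similar.

Fix $z\in\bbB$. A sum of momenta over an interval changes under $\si_z$ only when $z$ is an endpoint of the interval, and then it changes by $\pm\nabla p_z$. Therefore, if $z\pm1\in\bbB$,
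\[
(\si_z-1)F_s^1=\nabla p_z(\pi_{z-s}-\pi_{z+s})+\frac b4\big(p_{z^+}^2-p_{z^-}^2\big)(P_{z-1}-P_{z+1}).
\]
The difference $P_{z-1}-P_{z+1}$ involves only the four momenta $p_{z^\pm+s}$, $p_{z^\pm-s}$. The average over $s$ thus has squared norm at most $C\sum_s\rho_s^2\le C\Sigma$. For the two extreme springs one of $P_{z\pm1}$ is absent, and we use the bound $Cn$ instead. Next,
\[
(\si_z-1)F_s^2=\nabla p_z\big(\phi_zv_{z+s}-\phi_zv_{z-s}-\phi_{z+s}v_{z+2s}+\phi_{z-s}v_{z-2s}\big).
\]
Each of the four sums over $s$ has orthogonal terms, which gives the bound $C\Sigma$ again.

Finally, the factor $(\theta_{y^*}-1)P_y$ in $F_s^3$ changes only if $y=z\pm s$ or $y^*=z\pm1$, and the change has squared norm at most $Cs$. For each $s$ at most six values of $y$ are involved, and for each $y$ at most three values of $s$. Terms with different $y$ are orthogonal because of $\chi_y$, so the bound is $C\Sigma$ once more. Summing over $z$ ends the proof.
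\qed

\section{Proof of Theorem \ref{main}: the upper bound}\label{sec5}

Let $\ell=\lfloor N^{4/5}\rfloor$. We call a function $u$ \emph{negligible} if $|\langle h,u\rangle|\le CG_N^{1/2}N^{-1/10}$. By Lemma \ref{lm-three}, this is so in each of the following cases:
\begin{itemize}
\item[(i)] $u=\cA F$, with $\cD(F)\le CN^{-1/5}$;
\item[(ii)] $u=\dv g$, with $\fl(g)=0$ and $\cE(g)\le CN^{-1/5}$;
\item[(iii)] $\bbE[u|r]=0$ and $\|u\|^2\le CN\ell^{-4}$.
\end{itemize}
We shall show that the spatial average of the energy current is negligible.

\subsection*{Reduction to the long waves}

The energy current through the spring $y$ is
\[
j_y=-\tfrac12(p_{y^-}+p_{y^+})v_y+\tfrac\ga2\big(p_{y^-}^2-p_{y^+}^2\big).
\]
The function $H_y=\frac12\sum_{x<y}p_x^2+\sum_{y'<y}V_{y'}+\frac12V_y$ satisfies $\cL_0H_y=\la(1-p_1^2)-j_y$ and $\langle p_1^2-1,H_y\rangle=1$. Testing the equation for $h$ against $H_y$ and using Lemma \ref{lm-h}, we get $G_N=\langle h,j_y\rangle$ for every $y\in\bbB$.

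Let $k\ge0$ be an even function on $\mathbb Z$ with sum $1$, supported in $10\ell\le|t|\le11\ell$. We choose it so that its differences of order $i=0,1,2$ are $O(\ell^{-1-i})$. Let $\bar k(t)=\frac12(k(t+\frac12)+k(t-\frac12))$ and
\[
X=\frac1N\sum_{x,y}\bar k(x-y)p_xv_y .
\]
We have $\frac12(p_{y^-}+p_{y^+})-\sum_x\bar k(x-y)p_x=\sum_zc_{yz}\nabla p_z$, where $|c_{yz}|\le1$ and $c_{yz}=0$ for $|y-z|>12\ell$. By (F1) and the orthogonality of the $v_y$, the function $X+N^{-1}\sum_yj_y$ is the divergence of a flow with zero flux and energy at most $C\ell/N$. It is negligible by (ii). If we show that $X$ is negligible, then $G_N\le CG_N^{1/2}N^{-1/10}$, which is the upper bound in \eqref{main-eq}.

\subsection*{The energy of the long waves}

For $t-t'\in\mathbb Z$, let $\cK(t,t')=(2N)^{-1}(t+t')k(t-t')$. Define
\[
U=\frac12\sum_{x,x'}\cK(x,x')p_xp_{x'}+\frac1{2a}\sum_{y,y'}\cK(y,y')\pi_y\pi_{y'},\qquad Z_t=\sum_y\cK(t,y)\pi_y .
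\]
We also set $M(x,y)=\cK(x+\frac12,y)-\cK(x-\frac12,y)$ and
\[
B_y=\sum_xM(x,y)p_x,\qquad W_x=\sum_yM(x,y)\pi_y .
\]
The kernel $M$ is $O(\ell^{-2})$ and its differences are $O(\ell^{-3})$. The functions $B_y$ and $W_x$ are centered and have squared norms $O(\ell^{-3})$. They depend only on variables at distance at least $9\ell$ from $y$ and $x$, respectively.

Since $\cK(x,y^+)-\cK(x,y^-)+M(x,y)=\bar k(x-y)/N$, the operator $\cA$ maps the first sum in $U$ to $-X+\sum_yv_yB_y$. Applying \eqref{parts} with $Y=Z$ to the second sum, we obtain
\begin{equation}\label{AU}
\begin{aligned}
\cA U={}&-X+\sum_y(v_y-\pi_y)B_y-\frac b{2a}\sum_y\sum_{x=y^\pm}v_yp_xW_x\\
&+\frac1a\Big\{\partial_N^*\big(\alpha_NZ_{N+1/2}\big)-\partial_1^*\big(\alpha_1Z_{1/2}\big)\Big\}.
\end{aligned}
\end{equation}
The last line is the divergence of a flow with zero flux and energy $O(1/\ell)$, so it is negligible. If $z\pm1\in\bbB$, then
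\[
(\si_z-1)U=\nabla p_z\sum_x\big(\cK(z^-,x)-\cK(z^+,x)\big)p_x+\frac b{4a}\big(p_{z^+}^2-p_{z^-}^2\big)(Z_{z-1}-Z_{z+1}),
\]
which has squared norm $O(\ell^{-3})$. The two extreme springs and the thermostats contribute $O(1/\ell)$. Thus $\cD(U)\le C(N\ell^{-3}+\ell^{-1})$, and $\cA U$ is negligible by (i).

\subsection*{The nonlinear terms}

It remains to treat the two sums in the first line of \eqref{AU}. We consider the terms with $y\le N/2$. The others are handled in the same way, with all shifts made to the left. By \eqref{tension}, there are four kinds of terms. For each $s\in\{\ell+1,\dots,2\ell\}$, with $P^+_y$ defined as in Section \ref{sec3}, they can be written as
\begin{align*}
(\phi_yv_y-\phi_y'\theta_y)B_y&=\phi_y'\nabla p_y\big(P_y^+-\tfrac12\nabla p_y\big)B_y+\phi_y\big(v_{y+s}B_y+P_y^+\cA B_y\big)-\cA(\phi_yP_y^+B_y),\\
\chi_y(\theta_y-1)B_y&=\chi_y(\theta_y-\theta_{y+s})B_y+\chi_y(\theta_{y+s}-1)B_y,\\
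m_yB_y&=p_{y^-}(p_{y^+}-p_{y^++s})B_y+p_{y^-}p_{y^++s}B_y,\\
v_yp_xW_x&=v_y(p_x-p_{x+s})W_x+v_yp_{x+s}W_x,\qquad x=y^\pm .
\end{align*}
We sum these identities over $y$ and average them uniformly over $s$.

The first terms on the right are divergences of flows with zero flux. In the first identity the component at $z=y$ has squared norm $O(\ell\cdot\ell^{-3})$. In the other three we use (F2) or (F1). The component at $z$ is then a sum over $|y-z|\le2\ell+1$ of terms with squared norms $O(\ell^{-3})$. The factors $B_y$ and $W_x$ in this sum depend only on variables at distance at least $6\ell$ from $z$. Terms with different $y$ are therefore orthogonal, because of the centered factors $\chi_y$, $p_{y^-}$ and $v_y$, respectively. In all four cases the energy is $O(N\ell^{-2})$, and (ii) applies.

For the second terms, note that $\cA B_y=-\sum_{y'}(M(y'+\frac12,y)-M(y'-\frac12,y))v_{y'}$ has coefficients $O(\ell^{-3})$. After the summation and averaging, each second term is a combination of $O(N\ell^2)$ monomials with coefficients $O(\ell^{-3})$. Each set of variables occurs a bounded number of times, and each monomial contains a centered function of a momentum. Hence (iii) applies.

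The last term of the first identity gives $\cA F$, where $F$ is quadratic in $p$ and $\|F\|^2\le CN\ell^{-2}$. The Gaussian Poincar\'e inequality yields $\|\si_zF-F\|^2\le4(\|\partial_{z^-}F\|^2+\|\partial_{z^+}F\|^2)$. Therefore
\[
\cD(F)\le C\sum_x\|\partial_xF\|^2\le C\|F\|^2,
\]
and (i) applies. All the terms of \eqref{AU} other than $X$ are negligible, hence so is $X$. The proof of Theorem \ref{main} is complete.
\qed

\appendix

\section{Proof of Proposition \ref{prop-ness}}\label{app}

Let $\|f\|_1^2=\|f\|^2+\cD(f)$. Fix a smooth non-increasing function $\zeta$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,+\infty)$, and let $\zeta_R=\zeta(H/R)$. This function has compact support, $\cA\zeta_R=0$, $\si_z\zeta_R=\zeta_R$, and $|\partial_x\zeta_R|\le CR^{-1/2}$.

\subsection*{Proof of Lemma \ref{lm-energy}}

If $f$ is smooth and $\tilde f=\zeta_Rf$, integration by parts gives
\begin{equation}\label{local}
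\begin{aligned}
-\langle\zeta_R^2f,\cL_\eps^*f\rangle={}&\cD(\tilde f)-\la\|f\partial_1\zeta_R\|^2-\la\|f\partial_N\zeta_R\|^2\\
&-\eps\la\big\langle\partial_1\tilde f+f\partial_1\zeta_R,\ \partial_1^*\tilde f+f\partial_1\zeta_R\big\rangle .
\end{aligned}
\end{equation}
For $|\eps|\le1/4$ it follows that, uniformly in $R\ge1$,
\begin{equation}\label{local2}
\|\zeta_Rf\|_1\le C\big(\|\zeta_R\cL_\eps^*f\|+\|f1_{[H\le2R]}\|\big).
\end{equation}
For a general $f$, let $f_\eta$ be its convolution with a standard mollifier. The second order part of $\cL_\eps^*$ has constant coefficients, and the exchanges are bounded operators. By Friedrichs' commutator lemma, $\cL_\eps^*f_\eta\to\cL_\eps^*f$ in $L^2_{\rm loc}$ as $\eta\to0$. Applying \eqref{local2} to $f_\eta-f_{\eta'}$, we see that $\zeta_Rf_\eta\to\zeta_Rf$ in the norm $\|\cdot\|_1$. Thus \eqref{local} and \eqref{local2} hold for $f$. Letting $R\to+\infty$, we obtain first $\cD(f)<+\infty$, and then \eqref{energy}.
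\qed

\subsection*{An a priori estimate}

\begin{lemma}
Suppose that $\ga>0$. There exists $\eps_N>0$ such that, for $|\eps|\le\eps_N$ and centered $f$,
\begin{equation}\label{apriori}
\|f\|_1\le C_N\|\cL_\eps f\|\ \ \mbox{if }f\in\cP,\qquad\|f\|_1\le C_N\|\cL_\eps^*f\|\ \ \mbox{if }f,\cL_\eps^*f\in L^2 .
\end{equation}
\end{lemma}
\proof
Let $[f]=\sup\{\langle f,\cA F\rangle:F\in\cP,\ \|F\|_1\le1\}$. We first show that
\begin{equation}\label{hypo}
\|f\|^2\le C_N\big(\cD(f)+[f]^2\big).
\end{equation}
Consider the operator $\cW=\sum_y(v_y\partial_{r_y}-\partial_{r_y}^2)$ on functions $\psi\in C_c^\infty(\bbR^{\bbB})$. By \eqref{V}, the law of $r$ satisfies a Poincar\'e inequality, so $\|\nabla\psi\|\le C\|\cW\psi\|$. Bochner's identity and the lower bound on $V''$ then give $\|\nabla^2\psi\|\le C\|\cW\psi\|$. Moreover, $\cW$ is essentially self-adjoint and its kernel consists of the constants, so the functions $\cW\psi$ are dense among the centered functions of $r$. We refer to \cite[Chapters 3 and 4]{BGL} for these facts.

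Take $F=\sum_y\Pi_y\partial_{r_y}\psi$, where $\Pi_y=\sum_{x<y}p_x$. Since $\cA\Pi_y=v_y$ and $\langle\Pi_y\nabla p_z\rangle=-1_{[y=z]}$, we have $\bbE[\cA F|r]=\cW\psi$. Also, $\|F\|_1+\|\cA F-\cW\psi\|\le C_N\|\cW\psi\|$. Consequently,
\[
|\langle f,\cW\psi\rangle|\le C_N\big([f]+\|f-\bbE[f|r]\|\big)\|\cW\psi\| .
\]
This bounds $\|\bbE[f|r]\|$, and \eqref{hypo} follows from \eqref{poinc-p}.

Let $u$ stand for $\cL_\eps f$ or $\cL_\eps^*f$. Identity \eqref{energy}, which holds in both cases, gives $\cD(f)\le\|f\|\|u\|+C|\eps|\|f\|_1^2$. Pairing $u$ with $F\in\cP$ gives $[f]\le\|u\|+\cD(f)^{1/2}+C|\eps|\|f\|_1$. By \eqref{hypo},
\[
\|f\|_1^2\le C_N\big(\|f\|\|u\|+\|u\|^2+|\eps|\|f\|_1^2\big),
\]
which implies \eqref{apriori} for small $\eps$.
\qed

\subsection*{The steady state and its derivative}

For $F\in\cP$, estimate \eqref{apriori} applied to $F-\langle F\rangle$ gives
\[
|\langle\cL_\eps F\rangle|=|\eps|\la|\langle\partial_1F,p_1\rangle|\le C_N|\eps|\,\|\cL_\eps F\| .
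\]
For small $\eps$, the constant $1$ is therefore not in the closure of $\cL_\eps\cP$. Projecting it on the orthogonal complement and normalizing, we obtain $f_\eps\in L^2$ with $\cL_\eps^*f_\eps=0$ and $\langle f_\eps\rangle=1$. By \eqref{apriori}, every solution of $\cL_\eps^*f=0$ in $L^2$ equals $\langle f\rangle f_\eps$.

To see that $f_\eps\ge0$, write $\cL_\eps^*=\cM+\eps\la(p_1^2-1)$, where $\cM$ is a Markov generator. For smooth $f$ and smooth convex $\Psi$ we have $\cM\Psi(f)\ge\Psi'(f)\cM f$. Apply this to the mollifications of $f_\eps$, with $\Psi(t)=(t^2+\delta^2)^{1/2}$, and let $\eta\to0$ and then $\delta\to0$. We find that $\cL_\eps^*|f_\eps|\ge0$ as a distribution. Its total mass is $\lim_{R\to+\infty}\langle|f_\eps|,\cL_\eps\zeta_R\rangle=0$, so it vanishes. Hence $|f_\eps|=\langle|f_\eps|\rangle f_\eps$, and $f_\eps\ge0$.

The martingale problem for $\cL_\eps$ on $C_c^\infty$ is well posed, since the coefficients are smooth and there is no explosion. By Echeverr\'{\i}a's theorem \cite[Theorem 4.9.17]{EK}, a probability measure $\mu$ is then invariant if and only if $\int\cL_\eps F\,d\mu=0$ for all $F\in C_c^\infty$. Thus $\mu=f_\eps\nu_1$ is the only invariant probability measure with a density in $L^2$.

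Finally, $h^\eps=(f_\eps-1)/\eps$ is centered and solves $\cL_\eps^*h^\eps=-\la(p_1^2-1)$. By \eqref{apriori} it is bounded in $L^2$. Every weak limit point $h$, as $\eps\to0$, is centered and solves $\cL_0^*h=-\la(p_1^2-1)$. This equation has at most one centered solution, again by \eqref{apriori}. Therefore
\[
\frac{J_N}\eps=\la-\la\langle h^\eps,p_1^2-1\rangle\longrightarrow\la-\la\langle h,p_1^2-1\rangle ,
\]
which proves Proposition \ref{prop-ness} and Lemma \ref{lm-h}.
\qed

\end{document}
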